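\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Haar}{Haar}

\title{Hyperbolic groups with homogeneous horoballs or boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated group is virtually free or virtually a uniform rank-one lattice as soon as it is quasi-isometric to a space with a horoball, of any shape, whose horospheres carry a cobounded group action. The same holds for a hyperbolic group with a bounded parabolic quasi-action, or with a transitive locally compact group of boundary quasisymmetries. In the boundary of any other hyperbolic group, the orbits of quasi-actions without loxodromic elements are uniformly porous.
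\end{abstract}

\maketitle

\section{Introduction}

A rank-one symmetric space of non-compact type has a discrete cocompact group of isometries, and it also has groups of isometries that are transitive on a horosphere or on the boundary. Few spaces have both kinds of symmetry. For isometric actions on hyperbolic metric spaces this was made precise by Caprace--Cornulier--Monod--Tessera \cite[Theorems D and E]{CCMT}: the only models are symmetric spaces and trees. Riemannian results of this kind are due to Eberlein \cite{Eberlein} and Farb--Weinberger \cite{FW}. These arguments take place in the isometry group, which is locally compact. Two quasi-actions need not generate a quasi-action, so in coarse geometry there is no such group to work in.

Groves--Stark--Walsh--Whyte \cite{GSWW} recently obtained a coarse theorem for horoballs of one shape. They consider the warped product of a finitely generated group with a ray, with warping function $e^{-t}$. High in such a horoball one sees a solvable Lie group, to which a theorem of Dymarz--Fisher--Xie \cite{DFX} applies. In a general cusp the rates of contraction depend on the direction and on the height, and no limit need be homogeneous. We remove all assumptions on the shape. In fact, we do not need a cusp.

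\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated group that is not virtually free. The following are equivalent.
\begin{enumerate}
\item\label{i:lattice} $\Gamma$ is virtually a uniform lattice in the isometry group of a rank-one symmetric space.
\item\label{i:horoball} $\Gamma$ is quasi-isometric to a space with a homogeneous horoball.
\item\label{i:parabolic} $\Gamma$ is hyperbolic, and some quasi-action on $\Gamma$ without loxodromic elements fixes a point $\xi\in\p\Gamma$ and is cocompact on $\p\Gamma\setminus\{\xi\}$.
\item\label{i:transitive} $\Gamma$ is hyperbolic, and some second countable locally compact group acts continuously and transitively on $\p\Gamma$ by quasisymmetries.
\item\label{i:porous} $\Gamma$ is hyperbolic, and there is a distortion function $\eta$ so that for every $\varepsilon>0$, some group of $\eta$-quasi-M\"obius homeomorphisms of $\p\Gamma$ without loxodromic elements has an orbit that is not $\varepsilon$-porous.
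\end{enumerate}
\end{thm}

A {\it homogeneous horoball} is a hyperbolic space that is coarsely swept out by the translates of one geodesic ray, under a group of isometries that coarsely preserves height; see Definition~\ref{defn:horoball}. A subset $E$ of a compact metric space $Z$ is {\it $\varepsilon$-porous} if every ball of radius $r\le\diam Z$ contains a point at distance at least $\varepsilon r$ from $E$. In \eqref{i:lattice}, the word {\it virtually} allows a finite kernel. Symmetric spaces are always of non-compact type.

None of the groups in \eqref{i:horoball}--\eqref{i:porous} is assumed to be discrete or finitely generated, and no uniform distortion bound is assumed in \eqref{i:transitive}. Virtually free groups must be excluded, because of the automorphism groups of regular trees. The equivalence of \eqref{i:lattice} and \eqref{i:porous} is a gap theorem: outside the two classical families, an orbit of an elliptic or parabolic quasi-action misses a definite portion of every ball in the boundary.

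Warped horoballs are homogeneous, so Theorem~\ref{thm:main} extends \cite[Theorem 1.1]{GSWW}. Horoballs in Heintze groups are homogeneous too. That special case is known, by work of Carrasco Piaggio \cite{CP} for groups not of Carnot type and by \cite{DFX} for those of Carnot type. When $\p\Gamma$ is a $2$-sphere, \eqref{i:lattice} holds by the recently announced proof of Cannon's conjecture \cite{OpenAI}, which we do not use. Our argument does not settle whether a single parabolic element, whose orbits may well be porous, is enough to force \eqref{i:lattice}.

\subsection{Connection to geometrically finite actions}

A relatively hyperbolic group can act geometrically finitely on spaces that are not equivariantly quasi-isometric \cite{Healy}. The cusped spaces treated in \cite{GSWW} are those of constant horospherical distortion \cite{HH}. The next corollary covers all geometrically finite actions. We call a proper quasi-action {\it geometrically finite} if every boundary point is conical or bounded parabolic.

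\begin{corollary}\label{cor:gf}
Let $\Gamma$ be a non-elementary hyperbolic group. Suppose a finitely generated group $H$ has a geometrically finite quasi-action on $\Gamma$ with at least one parabolic point. Then there is a rank-one symmetric space in whose isometry group $\Gamma$ is virtually a uniform lattice and $H$ is virtually a non-uniform lattice.
\end{corollary}

\begin{corollary}\label{cor:manifold}
Let $M$ be a complete non-compact manifold of finite volume and pinched negative curvature. If $\widetilde M$ is quasi-isometric to a finitely generated group, then $\widetilde M$ is quasi-isometric to a rank-one symmetric space, and $M$ is homotopy equivalent to a locally symmetric manifold.
\end{corollary}

\begin{example}[Cusps of varying shape]
Let $f\colon\R\to\R$ be smooth, with $|f'|\le 1/2$ and $|f''|\le1/8$. The metric
\[ dt^2+e^{-2t+2f(t)}dx^2+e^{-2t-2f(t)}dy^2 \]
on $\R^3$ has pinched negative curvature, and $\{t\ge0\}$ is a homogeneous horoball. Its pointed limits as $t\to\infty$ have the same form, with $f'$ replaced by a limit of its translates. If $f'$ is aperiodic and uniformly recurrent, passing to a limit gains nothing. Comparing growth rates need not help either, since $f$ can be unbounded and sublinear.
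\end{example}

\subsection{Method of proof}

In Section~\ref{sec:limits} we pass to a limit, as in \cite{GSWW}. What we keep in the limit is a group of boundary maps that fixes a point and has a dense orbit. The main step, in Section~\ref{sec:confdim}, is to show that such a group forces the conformal dimension to be attained.

\begin{thm}[Theorem~\ref{thm:attain}]\label{thm:intro_attain}
Let $\Gamma$ be a hyperbolic group that is not virtually free, and let $Q$ be the Ahlfors regular conformal dimension of $\p\Gamma$. Suppose a uniformly quasi-M\"obius group $P$ without loxodromic elements fixes $\xi\in\p\Gamma$ and has a dense orbit. Then the quasisymmetry class of $\p\Gamma\setminus\{\xi\}$ contains a $P$-invariant Ahlfors $Q$-regular metric.
\end{thm}

Metrics of dimension close to $Q$ usually degenerate, because their doubling constants blow up. Averaging over the closure of $P$ replaces their Hausdorff measures by one fixed doubling measure. We can then take a limit and obtain a non-constant function of locally finite $Q$-energy on a punctured boundary. The minimum of two such functions with different punctures gives a bump function. Averaging bump functions produces the metric.

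In Section~\ref{sec:QI}, theorems of Bonk--Kleiner and Berestovskii identify the punctured boundary with a Carnot group. From there we conclude with \cite{DFX} and \cite{CCMT}, following \cite{GSWW}.

The study of quasisymmetrically invariant function spaces on a homogeneous boundary goes back to Pansu \cite{PansuDim}, and is central to \cite{CP}. Our controlled functions are a variant of his functions of finite energy; a similar inequality appears in \cite{OpenAI}. The use of weak tangents at the critical exponent is in the spirit of Keith--Laakso \cite{KL}. Related characterization problems for homogeneous metric spaces with an inversion were studied by Freeman--Le Donne \cite{FLD}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Boundaries}

See \cite{Heinonen} for quasisymmetric maps and doubling measures, and \cite{BH,KB} for hyperbolic groups.

\begin{notation}
When $\Gamma$ is a non-elementary hyperbolic group, we write $Z=\p\Gamma$ and fix a visual metric $d$ on $Z$. For $\xi\in Z$, we give $Z_\xi=Z\setminus\{\xi\}$ a metric $d_\xi$ with
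\[ \frac14\,\frac{d(x,y)}{d(x,\xi)\,d(y,\xi)}\le d_\xi(x,y)\le\frac{d(x,y)}{d(x,\xi)\,d(y,\xi)}; \]
see \cite{BHX}. Open balls for $d$ and $d_\xi$ are denoted $B$ and $B_\xi$.
\end{notation}

We use the following standard facts. The space $Z$ is compact and Ahlfors regular. The spaces $Z_\xi$ are proper and unbounded, and they are doubling and uniformly perfect with constants independent of $\xi$. A homeomorphism $f$ of $Z$ is quasi-M\"obius if and only if it is quasisymmetric. If it is $\eta$-quasi-M\"obius, then $f\colon Z_\xi\to Z_{f\xi}$ is $\eta'$-quasisymmetric, where $\eta'$ depends only on $\eta$. The action of $\Gamma$ on $Z$ is uniformly quasi-M\"obius and has no global fixed point. There is $\delta_0>0$ so that every triple of distinct points has a $\delta_0$-separated $\Gamma$-translate. If $Z$ is totally disconnected, then $\Gamma$ is virtually free.

Quasisymmetries take doubling measures to doubling measures, quantitatively. A doubling measure $m$ on $Z_\xi$ satisfies
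\begin{equation}\label{eq:reverse}
m(B_\xi(x,r))\le M(r/R)^\alpha\,m(B_\xi(x,R)),\qquad 0<r\le R,
\end{equation}
where $M,\alpha>0$ depend only on $Z$ and the doubling constant. The {\it Ahlfors regular conformal dimension} of $Z$ is the infimum of those $p$ for which $d$ is quasisymmetric to an Ahlfors $p$-regular metric.

\subsection{Quasi-actions and horoballs}\label{sec:horoballs}

Quasi-actions on $\Gamma$ correspond to uniformly quasi-M\"obius actions on $Z$, with control of the constants \cite{Paulin}. A quasi-action of a group $P$ on $\Gamma$ is quasi-conjugate to an isometric action on a graph, again with control of the constants. For this one takes the vertex set $P\times\Gamma$, and joins $(p,x)$ to $(q,y)$ if $(hp)\cdot x$ and $(hq)\cdot y$ are at distance at most $1$ for some $h\in P$. After replacing the graph by an ultrapower, we may assume that boundary points are joined by geodesics.

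Every element $g$ of a uniformly quasi-M\"obius group is therefore elliptic, parabolic or loxodromic. If $g$ is elliptic, some sequence of its positive powers converges to the identity. If $g$ is parabolic, all its forward orbits in $Z$ converge to its unique fixed point.

\begin{defn}[Homogeneous horoball]\label{defn:horoball}
Let $P$ act by isometries on a geodesic hyperbolic space $W$. A geodesic $\ell\colon I\to W$, defined on a closed interval, is {\it $D$-anchored} if
\[ \limsup_{t\to\sup I}\ d_W(p\ell(t),\ell(t))\le D\qquad\text{for every }p\in P. \]
The space $W$ is a {\it homogeneous horoball} if, for some $P$ and $D$, there is a $D$-anchored ray $\ell\colon[0,\infty)\to W$ whose $P$-translates are $D$-dense. A {\it space with a homogeneous horoball} is a metric space $X'$ for which there is such a $W$ with the following property. For each $R$ there are $t\ge R$ and $x\in X'$ so that the $R$-balls about $\ell(t)$ and $x$ are isometric as pointed spaces.
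\end{defn}

By \cite[Section 2.2]{GSWW}, this includes the spaces with a horoball considered there.

Suppose $W$ is $\delta$-hyperbolic and $P$ has no loxodromic elements. If $P$ has bounded orbits, then some $c\in W$ has an orbit of diameter at most $D=D(\delta)$. Otherwise $P$ fixes a point $c\in\p W$, and changes the Busemann functions at $c$ by an amount bounded in terms of $\delta$; see \cite[Section 3]{CCMT}. In both cases, every geodesic ending at $c$ is $D$-anchored for some $D=D(\delta)$. We call $c$ a {\it center} of $P$.

\subsection{Rigidity theorems}

\begin{thm}[Bonk--Kleiner]\label{thm:BK}
Let $Y$ be a compact Ahlfors $Q$-regular space, $Q\geq1$, with a uniformly quasi-M\"obius group action that is cocompact on distinct triples and has no global fixed point.
\begin{enumerate}
\item[(a)] If $Q=1$ and $Y$ has topological dimension $1$, then the action is quasisymmetrically conjugate to a M\"obius action on the circle \cite[Theorem 1.1]{BK02}.
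\item[(b)] If $Q>1$ is the Ahlfors regular conformal dimension of $Y$, then $Y$ is $Q$-Loewner \cite[Theorem 1.3]{BK05}. In particular, $Y$ is quasiconvex \cite[Chapter 8]{Heinonen}.
\item[(c)] The one-point compactification of any weak tangent of $Y$ is quasi-M\"obius equivalent to $Y$ \cite[Section 5]{BK02}.
\end{enumerate}
\end{thm}

\begin{thm}[Montgomery--Zippin, Berestovskii, Mitchell; see \cite{LD}]\label{thm:Ber}
A locally compact geodesic space of finite topological dimension with a transitive isometry group is a homogeneous sub-Finsler manifold. Its tangent cone at any point is a Carnot group with a Carnot--Carath\'eodory metric.
\end{thm}

\begin{thm}[\cite{DFX,CCMT}]\label{thm:DFX}
Let $N$ be a Carnot group of dimension at least $2$, and let $\R$ act on $N$ by dilations. A finitely generated group $\Gamma$ quasi-isometric to $N\rtimes\R$ is virtually a uniform lattice in the isometry group of a rank-one symmetric space.
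\end{thm}

Indeed, by \cite[Corollary 1.2]{DFX}, $\Gamma$ acts geometrically on $N\rtimes\R$ for some left-invariant Riemannian metric. The isometry group of this metric is hyperbolic and non-amenable, has connected boundary, and has a closed cocompact amenable subgroup. So \cite[Theorem D]{CCMT} applies.

\section{Horoball limits}\label{sec:limits}

\begin{defn}
Let $\Gamma$ be non-elementary hyperbolic. A {\it horospherical group at $\xi\in Z$} is a uniformly quasi-M\"obius group of homeomorphisms of $Z$ that fixes $\xi$, has no loxodromic elements, and has a dense orbit.
\end{defn}

We first produce horospherical groups, and then describe their structure.

\begin{lemma}\label{lem:anchor}
Let $\ell\colon I\to W$ be $D$-anchored, where triangles in $W$ are $\delta$-slim. Let $p\in P$ and $s,t\in I$.
\begin{enumerate}
\item[(a)] $|s-t|\le d_W(p\ell(t),\ell(s))+D$.
\item[(b)] If $t>s+d_W(p\ell(s),\ell(s))+2\delta$, then $d_W(p\ell(t),\ell(t))\le4\delta+3D$.
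\end{enumerate}
\end{lemma}

\begin{proof}
Let $T\to\sup I$. For (a), compare $T-t=d_W(p\ell(t),p\ell(T))$ with $T-s=d_W(\ell(s),\ell(T))$. For (b), consider the quadrilateral with vertices $\ell(s),\ell(T),p\ell(T),p\ell(s)$. The point $\ell(t)$ is within $2\delta$ of one of the other three sides, and by hypothesis this is not the side $[\ell(s),p\ell(s)]$. So $\ell(t)$ is within $2\delta+D+o(1)$ of some $p\ell(t')$. By (a), $|t-t'|\le2\delta+2D+o(1)$.
\end{proof}

\begin{prop}[Passing to a limit]\label{prop:limit}
For each $j$, let $P_j$ act by isometries on a geodesic $\delta$-hyperbolic space $W_j$ with a $D$-anchored geodesic $\ell_j$. Suppose there are $R_j\to\infty$ so that $\ell_j$ is defined on $[-R_j,R_j]$, and the $R_j$-ball about $\ell_j(0)$ lies in the $D$-neighborhood of $P_j\ell_j$. Suppose also that an ultralimit $W$ of the pointed spaces $(W_j,\ell_j(0))$ is quasi-isometric to a finitely generated group $\Gamma$. Then $\Gamma$ is hyperbolic, and it is two-ended or has a horospherical group.
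\end{prop}

\begin{proof}
The space $W$ is geodesic and hyperbolic, and the $\ell_j$ converge to a line $\ell$ in $W$. So $\Gamma$ is infinite and hyperbolic. Assume it is not two-ended, and identify $\p W$ with $Z$.

The sequences $(p_j)\in\prod P_j$ that move the basepoints a bounded distance define a group $P$ of isometries of $W$. By Lemma~\ref{lem:anchor}(b), $\ell$ is $(4\delta+3D)$-anchored for $P$. Hence $P$ fixes $\xi=\ell(+\infty)$. Moreover, each power of each element of $P$ moves some point by less than $4\delta+3D+1$, so no element is loxodromic.

A point at bounded distance from $\ell_j(0)$ is within $D$ of some $p_j\ell_j(t_j)$ for large $j$. By Lemma~\ref{lem:anchor}(a), the $t_j$ are bounded, so $(p_j)$ defines an element of $P$. Thus $P\ell$ is $D$-dense in $W$.

Let $y\in Z_\xi$, and choose $q_n\in W$ converging to $y$. Each $q_n$ is within $D$ of a line from $\xi$ to a point $e_n\in P\ell(-\infty)$. For large $n$, the point $q_n$ is far from $\ell([0,\infty))$. By thinness of triangles, the Gromov product of $q_n$ and $e_n$ at $\ell(0)$ tends to infinity. So $e_n\to y$, and $P\ell(-\infty)$ is dense.
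\end{proof}

\begin{prop}\label{prop:reduce}
If $\Gamma$ is not virtually free and satisfies \eqref{i:horoball} or \eqref{i:porous} of Theorem~\ref{thm:main}, then $\Gamma$ is non-elementary hyperbolic and has a horospherical group.
\end{prop}

\begin{proof}
Assume \eqref{i:horoball}, and use the notation of Definition~\ref{defn:horoball}. For $R=j$ we get points $\ell(t_j)\in W$ and $x_j\in X'$. An ultralimit of $(W,\ell(t_j))$ is isometric to the corresponding ultralimit of $(X',x_j)$. The latter is quasi-isometric to a pointed ultralimit of copies of $\Gamma$, which is $\Gamma$ itself. Apply Proposition~\ref{prop:limit} with $\ell_j(t)=\ell(t_j+t)$.

Assume \eqref{i:porous}. Let $a>1$ be the visual parameter of $d$. There are $\eta$-quasi-M\"obius groups $P_j$ without loxodromic elements, orbits $E_j$, and balls $B_j=B(z_j,a^{-n_j})$, so that every point of $B_j$ is within $a^{-n_j-k_j}$ of $E_j$, where $k_j\to\infty$. By Section~\ref{sec:horoballs}, $P_j$ acts by isometries on a space $W_j$ uniformly quasi-isometric to $\Gamma$, with a center $c_j$. We also regard $c_j$ as a point of $\Gamma\cup Z$. For large $j$ the orbit $E_j$ has more than one point, so $c_j\notin E_j$. Let $\ell_j$ be a geodesic from a point of $E_j$ to $c_j$. It is anchored, with a uniform constant.

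It remains to find large balls close to $P_j\ell_j$. We work in the Cayley graph, with Gromov products based at the identity, and write $C$ for constants independent of $j$. By uniform perfectness, $B(z_j,a^{-n_j}/2)$ contains two points with Gromov product at most $n_j+C$. One of them, say $y$, satisfies $(y|c_j)\le n_j+C$. Let $o_j$ lie on a ray to $y$, at distance $n_j+k_j/2$ from the identity. Its distance from $c_j$ is at least $k_j/2-C$.

Let $q$ be within $k_j/4$ of $o_j$, so that
\[ n_j+k_j/4\le|q|\le n_j+3k_j/4. \]
Then $q$ is within $C$ of a ray to some $y'\in Z$, and $(y'|y)\ge n_j+k_j/4-C$. For large $j$ we have $y'\in B_j$, so there is $e\in E_j$ with $(e|y')\ge n_j+k_j-C$. It follows that $q$ is within $C$ of a ray to $e$, and that $(e|c_j)\le n_j+C$. Hence $q$ is within $C$ of a geodesic from $e$ to $c_j$. By the Morse lemma, its image in $W_j$ is uniformly close to $P_j\ell_j$.

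Replace $\ell_j$ by a translate passing near the image of $o_j$, and parametrize it to do so at time $0$. Now Proposition~\ref{prop:limit} applies.
\end{proof}

\begin{lemma}[Control of scale]\label{lem:scale}
Let $P$ be a uniformly quasi-M\"obius group that fixes $\xi$ and has no loxodromic elements. Let $G$ be its closure in the homeomorphism group of $Z$. There is $A\geq1$ so that for $g\in G$ and $x,y\in Z_\xi$,
\begin{equation}\label{eq:scale}
d_\xi(x,gx)<d_\xi(x,y)\quad\Longrightarrow\quad A^{-1}d_\xi(x,y)\le d_\xi(gx,gy)\le A\,d_\xi(x,y).
\end{equation}
The group $G$ is locally compact, and each orbit map $G\to Z_\xi$ is proper.
\end{lemma}

\begin{proof}
The elements of $G$ are $\eta'$-quasisymmetric on $Z_\xi$ for a single $\eta'$. By uniform perfectness, there is $\lambda>2$ so that for all $x$ and $r$ some point $z$ satisfies $2r<d_\xi(x,z)\le\lambda r$. Let $A=\eta'(\lambda)+1$. It suffices to prove \eqref{eq:scale} for $g\in P$.

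Put $r=d_\xi(x,y)$, and suppose $d_\xi(gx,gy)<r/A$. Then $g$ maps the closed ball of radius $\lambda r$ about $x$ into $B_\xi(x,2r)$, and so do all its positive powers. These powers cannot accumulate at the identity, and $g^nx$ does not tend to $\xi$. So $g$ is loxodromic, a contradiction. This proves the lower bound. If $d_\xi(gx,gy)>r$, the lower bound applies to $g^{-1}$ and the pair $gx,gy$, and gives the upper bound.

Given $x$ and $R$, choose $y$ with $d_\xi(x,y)>R$. By \eqref{eq:scale}, the elements with $d_\xi(x,gx)\le R$ send $(x,y,\xi)$ into a compact set of distinct triples. They therefore form a compact subset of $G$.
\end{proof}

\begin{lemma}[Haar measure]\label{lem:haar}
Let $G$ be the closure of a horospherical group at $\xi$. Then $G$ is unimodular and transitive on $Z_\xi$. The measure
\begin{equation}\label{eq:m}
m(E)=\Haar\{g\in G: gx\in E\}
\end{equation}
on $Z_\xi$ is doubling and does not depend on $x\in Z_\xi$.
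\end{lemma}

\begin{proof}
Orbits are closed in $Z_\xi$ by Lemma~\ref{lem:scale}, and one is dense, so $G$ is transitive. Fix $o\in Z_\xi$, and define $m$ by \eqref{eq:m} with $x=o$ and a left Haar measure. It is a non-zero $G$-invariant Radon measure.

Let $x'\in B_\xi(x,2r)$, and choose $g\in G$ with $gx'=x$. Choose $y$ with $2r<d_\xi(x',y)\le\lambda r$. By \eqref{eq:scale}, $d_\xi(x,gy)\le A\lambda r$. By quasisymmetry, $gB_\xi(x',\varepsilon r)\subseteq B_\xi(x,r)$ for a uniform $\varepsilon>0$. Since $B_\xi(x,2r)$ is covered by boundedly many balls $B_\xi(x',\varepsilon r)$, the measure $m$ is doubling.

For $h\in G$, the measure defined by \eqref{eq:m} with $x=ho$ is $\chi(h)m$, where $\chi$ is the modular homomorphism or its inverse. If $ho=o$, then $\chi(h)=1$. Otherwise let $r=d_\xi(o,ho)$. By \eqref{eq:scale}, $go\in B_\xi(o,r)$ implies $gho\in B_\xi(o,(A+1)r)$. Thus
\[ m(B_\xi(o,r))\le\chi(h)\,m(B_\xi(o,(A+1)r)). \]
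So $\chi$ is bounded away from zero, and hence trivial.
\end{proof}

\begin{corollary}\label{cor:two}
Suppose $\Gamma$ has a horospherical group and is not virtually free. Then the quasisymmetries of $Z$ act transitively on ordered pairs of distinct points. Moreover, $Z$ and all the spaces $Z_\zeta$ are connected.
\end{corollary}

\begin{proof}
The first claim holds since $G$ is transitive on $Z_\xi$ and $\Gamma$ moves $\xi$. Some component of $Z$ contains two points, so any two points lie in a common component. Every continuum has a non-cut point, so no point of $Z$ is a cut point.
\end{proof}

\section{Attainment of conformal dimension}\label{sec:confdim}

\begin{notation}
In this section $\Gamma$ is hyperbolic and not virtually free, $G$ is the closure of a horospherical group at $\xi$, and $m$ is the measure \eqref{eq:m}. Let $Q$ be the Ahlfors regular conformal dimension of $Z$. Since $Z$ is connected, $Q\ge1$. For $x,y\in Z_\xi$ and $r=d_\xi(x,y)$, put
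\[ v(x,y)=m(B_\xi(x,r))+m(B_\xi(y,r)). \]
\end{notation}

We will show that $v^{1/Q}$ is comparable to an invariant metric.

\begin{defn}[Controlled functions]
Let $p\ge1$. A continuous real function $u$ on a metric space $(Y,d_Y)$ is {\it $p$-controlled} by a Borel measure $\mu$, with constant $K\geq1$, if
\begin{equation}\label{eq:control}
|u(x)-u(y)|^p\le\mu\bigl(B_Y(x,K\,d_Y(x,y))\bigr)
\end{equation}
for all $x,y\in Y$. A continuous function on an open subset of $Z$ is {\it locally $p$-controlled} if each point of its domain has a neighborhood on which \eqref{eq:control} holds, for the metric $d$, some $K$, and some finite measure on $Z$. Let $\cF_p$ be the set of locally $p$-controlled functions defined on all of $Z$.
\end{defn}

If $f\colon Y'\to Y$ is a quasisymmetric homeomorphism, then
\begin{equation}\label{eq:balls}
f^{-1}B_Y\bigl(fx,K\,d_Y(fx,fy)\bigr)\subseteq B_{Y'}\bigl(x,K'd_{Y'}(x,y)\bigr),
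\end{equation}
where $K'$ depends only on $K$ and the distortion of $f$. So controlled functions pull back to controlled functions, with no change in the mass of the measure. Also, a Lipschitz function of finitely many locally $p$-controlled functions is locally $p$-controlled. In particular, $\cF_p$ is a vector lattice that contains the constants and is invariant under the quasisymmetries of $Z$. It contains the Lipschitz functions of every Ahlfors $p$-regular metric quasisymmetric to $d$, since these are controlled by a multiple of Hausdorff measure.

\begin{lemma}[Averaging]\label{lem:average}
Let $u\in\cF_p$ and $\delta>0$. There is $C$ so that, for every $\gamma\in\Gamma$ such that $u$ vanishes on $B(\gamma\xi,\delta)$,
\[ \int_G|u(\gamma gx)-u(\gamma gy)|^p\,dg\le C\,v(x,y)\qquad\text{for all }x,y\in Z_\xi. \]
\end{lemma}

\begin{proof}
We may assume $u\neq0$. By compactness, there are $s>0$, $K$, and a finite measure $\mu$ so that \eqref{eq:control} holds whenever $d(x,y)<s$. Shrink $s$ so that $4Ks<\delta$. No constant below depends on $\gamma$.

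Put $\zeta=\gamma\xi$ and $\Omega=Z\setminus B(\zeta,\delta/2)$. On $\Omega$, the metrics $d$ and $d_\zeta$ are uniformly comparable. Suppose $x,y\in Z_\zeta$ and $u(x)\ne u(y)$. Then $x$ or $y$ lies outside $B(\zeta,\delta)$. If $d(x,y)<s$, then $x$, $y$ and the ball $B(x,Kd(x,y))$ lie in $\Omega$. So this ball lies in $B_\zeta(x,K_1d_\zeta(x,y))$ for a uniform $K_1$. If $d(x,y)\ge s$, then $d_\zeta(x,y)$ is bounded below. In this case $B_\zeta(x,K_1d_\zeta(x,y))$ contains all of $\Omega$ once $K_1$ is large. Therefore $u$ is $p$-controlled on $(Z_\zeta,d_\zeta)$, with constant $K_1$, by $\mu|_\Omega$ plus an atom in $\Omega$ of mass $(\max u-\min u)^p$.

By \eqref{eq:balls}, $u\circ\gamma$ is $p$-controlled on $Z_\xi$, with a uniform constant, by a measure $\nu$ of uniformly bounded mass. Applying \eqref{eq:balls} again, to $g\in G$, gives
\[ |u(\gamma gx)-u(\gamma gy)|^p\le\nu(gE),\qquad E=B_\xi(x,K_2d_\xi(x,y)). \]
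Since $G$ is unimodular, Haar measure is invariant under inversion. By Fubini's theorem and Lemma~\ref{lem:haar},
\[ \int_G\nu(gE)\,dg=\int\Haar\{g:g^{-1}z\in E\}\,d\nu(z)=\nu(Z_\xi)\,m(E). \]
The lemma follows because $m$ is doubling.
\end{proof}

The $p$-th root of the integral in Lemma~\ref{lem:average} is a pseudometric on $Z_\xi$. It is $G$-invariant, as Haar measure is right-invariant.

\begin{prop}[The critical exponent]\label{prop:critical}
There is a point $\xi'\in Z$ and a non-constant locally $Q$-controlled function on $Z_{\xi'}$.
\end{prop}

\begin{proof}
Choose Ahlfors $p_j$-regular metrics quasisymmetric to $d$, with $p_j\to Q$. Each provides a non-zero $u_j\in\cF_{p_j}$ that vanishes near $\xi$. Lemma~\ref{lem:average}, with $\gamma=1$, gives a non-zero pseudometric $\rho_j$ on $Z_\xi$ for which $\rho_j^{p_j}/v$ is bounded off the diagonal. Rescale $\rho_j$ so that the supremum of this ratio is $1$. Choose a pair $x_j,y_j$ where the ratio is at least $1/2$, and put
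\[ w_j=\frac{\rho_j(x_j,\,\cdot\,)}{v(x_j,y_j)^{1/p_j}},\qquad m_j=\frac{2m}{v(x_j,y_j)}. \]
Then $w_j(x_j)=0$ and $w_j(y_j)\ge1/2$. The function $w_j$ is $p_j$-controlled on $Z_\xi$ by $m_j$, with constant $2$. The measures $m_j$ all have the same doubling constant, and $m_j(B_\xi(x_j,d_\xi(x_j,y_j)))\le2$.

Choose $\gamma_j\in\Gamma$ so that the triple $\gamma_j(x_j,y_j,\xi)$ is $\delta_0$-separated. After passing to a subsequence, these triples converge to a triple $(x',y',\xi')$. On $Z_{\gamma_j\xi}$, the function $w_j'=w_j\circ\gamma_j^{-1}$ is $p_j$-controlled by $m_j'=(\gamma_j)_*m_j$, with a uniform constant. The measures $m_j'$ are uniformly doubling, and give mass at most $2$ to a ball of fixed radius about $\gamma_jx_j$.

On any compact subset of $Z_{\xi'}$, the metrics $d_{\gamma_j\xi}$ are uniformly comparable to $d$ for large $j$. So the $m_j'$ have bounded mass there, and by \eqref{eq:reverse} the $w_j'$ are equicontinuous and bounded there. Pass to a subsequence along which $w_j'\to w$ locally uniformly on $Z_{\xi'}$, and $m_j'$ converges weakly to a Radon measure $\mu$ on $Z_{\xi'}$. Then $w(x')=0$ and $w(y')\ge1/2$. We have $\limsup m_j'(E)\le\mu(E)$ for compact $E\subseteq Z_{\xi'}$. Hence \eqref{eq:control} holds near each point of $Z_{\xi'}$, for $w$, the exponent $Q$, and the restriction of $\mu$ to a compact neighborhood.
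\end{proof}

The function $w$ may be badly behaved at $\xi'$, and may have unbounded level sets. We remove the singularity by cutting $w$ off with a copy of itself that is singular elsewhere.

\begin{prop}[Cutoff functions]\label{prop:cutoff}
For any two disjoint closed subsets of $Z$, there is a function in $\cF_Q$ equal to $1$ on the first and $0$ on the second.
\end{prop}

\begin{proof}
Let $w$ and $\xi'$ be as in Proposition~\ref{prop:critical}. Since $Z_{\xi'}$ is connected, $w$ fails to be locally constant at some point $z_0$. Choose $z_1,z_2\in Z_{\xi'}$ with $w(z_1)\ne w(z_2)$. By Corollary~\ref{cor:two}, there is a quasisymmetry $f$ of $Z$ with $f(z_0)=z_1$ and $f(\xi')=z_2$. The point $\zeta=f^{-1}(\xi')$ differs from $z_0$ and $\xi'$. Define
\[ b_1=|w-w(\zeta)|\ \text{ on }Z_{\xi'},\qquad b_2=|w\circ f-w(z_2)|\ \text{ on }Z_\zeta. \]
Both functions are locally $Q$-controlled, and each vanishes at the puncture of the other. The function $b_2$ is positive near $z_0$, and $b_1$ does not vanish identically near $z_0$. So there are a point $z\notin\{\xi',\zeta\}$ and $\varepsilon>0$ with $b_1(z)>\varepsilon$ and $b_2(z)>\varepsilon$. The function
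\[ b=\max\{\min\{b_1,b_2\}-\varepsilon,\,0\} \]
vanishes on punctured neighborhoods of both $\xi'$ and $\zeta$. It therefore extends by zero to an element of $\cF_Q$, and $b(z)>0=b(\zeta)$.

By Corollary~\ref{cor:two}, the compositions of $b$ with quasisymmetries separate the points of $Z$. By the lattice form of the Stone--Weierstrass theorem, $\cF_Q$ is uniformly dense in the continuous functions on $Z$. So some element of $\cF_Q$ exceeds $1$ on the first set and is negative on the second. Truncate it to take values in $[0,1]$.
\end{proof}

\begin{thm}\label{thm:attain}
There is a $G$-invariant metric $\rho$ on $Z_\xi$ comparable to $v^{1/Q}$. It is Ahlfors $Q$-regular and quasisymmetric to $d_\xi$.
\end{thm}

\begin{proof}
Let $\rho$ be the supremum of all $G$-invariant pseudometrics bounded above by $v^{1/Q}$. It is itself such a pseudometric, and we must bound it from below.

Let $x\ne y$ in $Z_\xi$, put $r=d_\xi(x,y)$, and choose $\gamma\in\Gamma$ so that $\gamma(x,y,\xi)$ is $\delta_0$-separated. The map $\gamma\colon Z_\xi\to Z_{\gamma\xi}$ is uniformly quasisymmetric. So there are $\varepsilon\in(0,\delta_0/2)$ and $c\in(0,1/(2A))$, independent of $x$ and $y$, with
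\[ \gamma^{-1}B(\gamma x,\varepsilon)\subseteq B_\xi\bigl(x,r/(2A)\bigr),\qquad \gamma B_\xi(x,cr)\subseteq B(\gamma x,\varepsilon/4). \]
Cover $Z$ by finitely many balls $B(z_i,\varepsilon/4)$. By Proposition~\ref{prop:cutoff}, there are $u_i\in\cF_Q$ equal to $1$ on $B(z_i,\varepsilon/2)$ and to $0$ outside $B(z_i,3\varepsilon/4)$. This finite family does not depend on $x$ and $y$.

Choose $i$ with $\gamma x\in B(z_i,\varepsilon/4)$, and let $u=u_i\circ\gamma$. Then $u=1$ on $B_\xi(x,cr)$ and $u=0$ outside $B_\xi(x,r/(2A))$. Also $u_i$ vanishes on $B(\gamma\xi,\delta_0/2)$. By Lemma~\ref{lem:average}, the invariant pseudometric
\[ \sigma(x_1,x_2)=\Bigl(\int_G|u(gx_1)-u(gx_2)|^Q\,dg\Bigr)^{1/Q} \]
satisfies $\sigma\le Cv^{1/Q}$, with $C$ independent of $x$ and $y$. Hence $\sigma\le C\rho$.

Suppose $gx\in B_\xi(x,cr)$. By \eqref{eq:scale}, $d_\xi(x,gy)\ge r/A-cr>r/(2A)$. So $u(gx)=1$ and $u(gy)=0$. By \eqref{eq:m} and the doubling property,
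\[ C^Q\rho(x,y)^Q\ge\sigma(x,y)^Q\ge m(B_\xi(x,cr))\ge c'\,v(x,y) \]
for a uniform $c'>0$. Thus $\rho$ is comparable to $v^{1/Q}$.

Now $\rho(x,y)^Q$ is comparable to $m(B_\xi(x,d_\xi(x,y)))$. The doubling property and \eqref{eq:reverse} show that $\rho$ is quasisymmetric to $d_\xi$. They also show that a $\rho$-ball of radius $t$ lies between two concentric $d_\xi$-balls of measure comparable to $t^Q$. So $\rho$ is Ahlfors $Q$-regular.
\end{proof}

\section{Quasi-isometry to a symmetric space}\label{sec:QI}

\begin{thm}\label{thm:rigid}
Let $\Gamma$ be a hyperbolic group that is not virtually free and has a horospherical group. Then $\Gamma$ is virtually a uniform lattice in the isometry group of a rank-one symmetric space.
\end{thm}

\begin{proof}
Let $\rho$ be the metric of Theorem~\ref{thm:attain}, and fix $o\in Z_\xi$. The sphericalization of $\rho$ is a metric $\widehat\rho$ on $Z$ comparable to
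\[ \frac{\rho(x,y)}{(1+\rho(o,x))(1+\rho(o,y))} \]
on $Z_\xi$; see \cite[Section 2]{BK02}. It is quasi-M\"obius equivalent to $d$, and hence quasisymmetric to $d$. Sphericalization preserves Ahlfors $Q$-regularity \cite{LS}. So Theorem~\ref{thm:BK} applies to the action of $\Gamma$ on $(Z,\widehat\rho)$.

If $Q=1$, then the continuum $Z$ has topological dimension $1$. By Theorem~\ref{thm:BK}(a), $\Gamma$ acts on the circle by M\"obius maps, properly and cocompactly on triples. So it acts geometrically on the hyperbolic plane.

Suppose $Q>1$. By Theorem~\ref{thm:BK}(b), $\widehat\rho$ is quasiconvex. Near $o$ it is bi-Lipschitz to $\rho$. Since $G$ is transitive and preserves $\rho$, there are $\varepsilon,C>0$ so that any two points with $\rho(x,y)<\varepsilon$ are joined by a path of $\rho$-length at most $C\rho(x,y)$. As $Z_\xi$ is connected, the path metric of $\rho$ is finite. It is $G$-invariant and uniformly locally bi-Lipschitz to $\rho$, so it is complete and geodesic.

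By Theorem~\ref{thm:Ber}, the tangent cone of this path metric at $o$ is a Carnot group $N$. Thus $(Z,\widehat\rho)$ has a weak tangent bi-Lipschitz to $N$. This tangent is $Q$-regular, so $\dim N\ge2$. By Theorem~\ref{thm:BK}(c), $Z$ is quasi-M\"obius equivalent to $N\cup\{\infty\}=\p(N\rtimes\R)$. Hence $\Gamma$ is quasi-isometric to $N\rtimes\R$ \cite{Paulin}, and Theorem~\ref{thm:DFX} completes the proof.
\end{proof}

One more estimate is needed for bounded parabolic groups.

\begin{lemma}\label{lem:small}
Let $P$ be a uniformly quasi-M\"obius group that fixes $\xi$ and has no loxodromic elements. Let $F\subseteq Z_\xi$ be compact, and let $o\in F$. For each $\varepsilon>0$ there is $C_\varepsilon$ so that, in the metric $d_\xi$,
\[ \diam(gF)\le\varepsilon\,d_\xi(o,go)+C_\varepsilon\qquad\text{for all }g\in P. \]
\end{lemma}

\begin{proof}
Suppose $\diam(gF)>\varepsilon\,d_\xi(o,go)$. Then $d_\xi(go,o)\le(2/\varepsilon)\,d_\xi(go,gy)$ for some $y\in F$. Applying $g^{-1}$ gives $d_\xi(o,g^{-1}o)\le\eta'(2/\varepsilon)\diam F$. By Lemma~\ref{lem:scale}, such elements $g$ lie in a compact subset of the closure of $P$. On that subset, $\diam(gF)$ is bounded.
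\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{i:lattice}, so that $\Gamma$ is quasi-isometric to a rank-one symmetric space. The nilpotent factor of an Iwasawa decomposition gives \eqref{i:horoball}, \eqref{i:parabolic} and \eqref{i:porous}, and the full isometry group gives \eqref{i:transitive}. Conversely, each of \eqref{i:horoball} and \eqref{i:porous} implies \eqref{i:lattice}, by Proposition~\ref{prop:reduce} and Theorem~\ref{thm:rigid}.

Assume \eqref{i:parabolic}, and let $P$ be the induced group of boundary maps. Choose a compact $F$ with $PF=Z_\xi$, and a point $o\in F$. Let $y\in B_\xi(o,R)$, say $y\in gF$. For $\varepsilon\leq1/2$, Lemma~\ref{lem:small} gives $d_\xi(y,go)\le2\varepsilon R+2C_\varepsilon$. Now let $z\to\xi$ in $Z_\xi$, and put $t=d(z,\xi)$. The ball $B(z,t/2)$ lies in $B_\xi(o,R)$ with $R$ comparable to $1/t$. On $B(z,3t/4)$ the metric $d$ is comparable to $t^2d_\xi$. So the largest $d$-distance from a point of $B(z,t/2)$ to the orbit $Po$, divided by $t$, tends to zero. The orbit is therefore not porous for any constant, and \eqref{i:porous} holds.

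Assume \eqref{i:transitive}. If $Z$ were disconnected, then $\Gamma$ would split over a finite group, and some component of $Z$ would be a point. By transitivity, $Z$ would be totally disconnected, which is excluded. So $Z$ is connected, and hence locally connected; see \cite{KB}. It is also finite-dimensional. By Montgomery--Zippin \cite{MZ}, the action factors through a Lie group, and $Z$ is a manifold. Thus $Z$ is a sphere \cite[Theorem 4.4]{KB}. If it is a circle, then \eqref{i:lattice} holds by the convergence group theorem \cite{Gabai,CJ}. Otherwise $Z$ is simply connected, and by a theorem of Montgomery \cite{Montgomery} some compact subgroup $L$ of the Lie group is transitive.

Since $Z$ is uniformly perfect, each quasisymmetry of $Z$ is $\eta_k$-quasi-M\"obius for some integer $k$, where $\eta_k(t)=k\max\{t^k,t^{1/k}\}$. These conditions define closed subsets of $L$. By Baire's theorem one of them has interior, and finitely many of its translates cover $L$. So $L$ is uniformly quasi-M\"obius. Being compact, it has no loxodromic elements. Its orbit $Z$ is not porous, so \eqref{i:porous} holds.
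\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gf}]
Let $P\le H$ be the stabilizer of a bounded parabolic point $\xi$. The group $H$ is hyperbolic relative to its maximal parabolic subgroups \cite{Yaman}, so $P$ is finitely generated \cite{Osin}.

We first check that $\Gamma$ is not virtually free. Let $(g_i)$ be a geodesic ray in a Cayley graph of $P$, and let $o\in Z_\xi$. Then $g_io\to\xi$. Apply Lemma~\ref{lem:small} to the set consisting of $o$ and its images under the generators and their inverses. This shows that
\[ d_\xi(g_io,g_{i+1}o)/d_\xi(o,g_io)\to0. \]
So $Z_\xi$ is not uniformly disconnected. The punctured boundary of a virtually free group is quasisymmetric to an ultrametric space, and hence is uniformly disconnected. Thus $\Gamma$ is not virtually free.

By Theorem~\ref{thm:main}, $\Gamma$ is virtually a uniform lattice in the isometry group of a rank-one symmetric space $X$. Now $H$ acts on $\p X$, with finite kernel, as a discrete uniformly quasi-M\"obius group. All but countably many points are conical. By the theorems of Tukia \cite{Tukia}, Chow \cite{Chow} and Pansu \cite{PansuCC}, and by \cite{Gabai,CJ} for the circle, this action is topologically conjugate to the boundary action of a discrete group of isometries of $X$. This is the argument used for \cite[Theorem 1.3]{HH}. The resulting group is geometrically finite with full limit set, so it is a lattice \cite{Bowditch}. It has a parabolic point, so it is non-uniform.
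\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
The group $\pi_1M$ is finitely generated and acts geometrically finitely on $\widetilde M$, with a parabolic point \cite{Bowditch}. So Corollary~\ref{cor:gf} applies. As $\pi_1M$ is torsion-free, the finite kernel in its proof is trivial, and $\pi_1M$ is isomorphic to a lattice. The corresponding locally symmetric manifold and $M$ are aspherical, so they are homotopy equivalent.
\end{proof}

\end{document}
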